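\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\dist}{\operatorname{dist}}

\title[A complete Jarn\'ik theorem for missing digit sets]{A complete Jarn\'ik theorem for typical missing digit sets in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
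Let $K\subset\R^d$ be a missing digit set of dimension $s$ in a prime base. Under a Fourier condition on its digit set, we determine the $t$-dimensional Hausdorff measure of the set of $\psi$-well approximable points of $K$, for every non-increasing $\psi$ and every $0<t<s$. The measure is zero when two explicit series converge, and is infinite otherwise. In particular, the analogue of the Bugeaud--Durand dimension formula holds at every exponent, on both sides of its phase transition. We also find the order of magnitude of the number of rational points of height at most $T$ within distance $r$ of $K$, uniformly for $0\le r\le 1/T$. When $d$ is large, the condition holds for almost all digit sets with $s/d$ bounded away from $0$ and $1$, and for the $d$-th power of the middle-third Cantor set.
\end{abstract}
\maketitle

\section{Introduction}
Write $|\cdot|$ for the supremum norm on $\R^d$. Given $\psi:\N\to\R_+$, the $\psi$-well approximable points form the set
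$$W(\psi)=\big\{x\in\R^d:|qx-p|<\psi(q)\text{ for infinitely many }(p,q)\in\Z^d\times\N\big\}.$$
We abbreviate this to $W(v)$ when $\psi(q)=q^{-v}$. Dirichlet's theorem says that $W(1/d)=\R^d$. For monotonic $\psi$, a single series decides the size of $W(\psi)$.

\begin{theorem*}[Khintchine, \cite{Khintchine}; Jarn\'ik, \cite{Jarnik}]
Let $\psi$ be non-increasing, let $0<t\le d$, and let $H^t$ denote $t$-dimensional Hausdorff measure. Then,
$$H^t(W(\psi)\cap[0,1]^d)=\begin{cases}0&\text{ if }\sum_q q^d(\psi(q)/q)^t<\infty,\\ H^t([0,1]^d)&\text{ if }\sum_q q^d(\psi(q)/q)^t=\infty.\end{cases}$$
\end{theorem*}

Mahler \cite{Mahler} asked how well points of the middle-third Cantor set can be approximated by rationals inside and outside that set. This leads to the problem of replacing $[0,1]^d$ above by a self-similar set $K$.

Khintchine's part of the problem, $t=\dim_H(K)$, has been solved. After work of Weiss \cite{Weiss}, of Kleinbock, Lindenstrauss, and Weiss \cite{KLW}, of Yu \cite{Yu}, and of Khalil and Luethi \cite{KL}, the zero-one law for strongly irreducible self-similar measures was proved by B\'enard, He, and Zhang \cite{BHZ,BHZ2025}.

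Jarn\'ik's part is expected to look different, because $K$ may contain many more rationals than a random set of its size. Levesley, Salp, and Velani \cite{LSV} used these rationals to show that $\dim_H(W(v)\cap K)\ge\dim_H(K)/(v+1)$ for the middle-third Cantor set. The general upper bound of Pollington and Velani \cite{PV} is twice as large. The expected answer has a phase transition.

\begin{conjecture*}[Bugeaud and Durand, \cite{BD}]
For the middle-third Cantor set $K$ and every $v\ge1$,
$$\dim_H(W(v)\cap K)=\max\Big\{\dim_H(K)-1+\frac2{v+1},\ \frac{\dim_H(K)}{v+1}\Big\}.$$
\end{conjecture*}

For $v$ close to $1$, this formula was proved for sufficiently thick missing digit sets by Yu \cite{Yu} and by Chow, Varj\'u, and Yu \cite{CVY}. For self-similar subsets of $\R$ with the open set condition, Chen \cite{Chen} obtained the upper bound near $v=1$ and a lower bound tending to $\dim_H(K)$ as $v\downarrow1$. He and Liao \cite{HL1,HL2} then proved
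$$\dim_H(W(v)\cap K)=\dim_H(K)-d+\frac{d+1}{v+1}\qquad\text{for }\ \frac1d<v<\frac1d+\varepsilon_K,$$
with infinite Hausdorff measure in this dimension, for every strongly irreducible self-similar $K\subset\R^d$ with the open set condition. None of these results reaches the phase transition.

We solve Jarn\'ik's part of the problem, with no restriction on the decay of $\psi$, for a large class of missing digit sets in high dimension. Let $b$ be a prime and let $D\subset\{0,\dots,b-1\}^d$ satisfy $2\le\#D<b^d$. Put
$$K=\Big\{\sum_{j\ge1}u_jb^{-j}:u_j\in D\Big\},\qquad s=\dim_H(K)=\frac{\log\#D}{\log b},\qquad g(\theta)=\Big|\frac1{\#D}\sum_{u\in D}e^{2\pi iu\cdot\theta}\Big|.$$
We call $D$ \emph{well spread} if there is an integer $m\ge2$ such that
\begin{equation}\label{spread}
m\le\frac{s(d-s)}{16d}\qquad\text{and}\qquad\sum_{y\in\{0,\dots,b-1\}^d}g\Big(\theta+\frac yb\Big)^m\le b^{1/8}\quad\text{for all }\theta\in\R^d.
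\end{equation}
This is the typical situation. Fix $b$ and $0<\delta<1/2$. Among the digit sets of any given size with $\delta\le s/d\le1-\delta$, the proportion that are well spread tends to $1$ as $d\to\infty$. The digit set of the $d$-th power of the middle-third Cantor set is well spread for $d\ge1250$. See Proposition \ref{examples}.

Our first result is a counting theorem. The denominator of $x\in\mathbb{Q}^d$ is the least $q\in\N$ with $qx\in\Z^d$. Let $N(T,r)$ be the number of $x\in\mathbb{Q}^d$ with denominator at most $T$ and $\dist(x,K)\le r$.

\begin{theorem}\label{count}
Let $D$ be well spread. Then, for all large $T$ and all $0\le r\le1/T$,
$$N(T,r)\asymp T^{d+1}r^{d-s}+T^s\log T,$$
where the implicit constants depend only on $b$ and $D$.
\end{theorem}

This is a sharp form, for these sets, of the counting estimate conjectured in \cite[\S2.2]{BD}. The case $r=0$ is a sharp form of the analogue of a conjecture of Broderick, Fishman, and Reich \cite{BFR}. Each of the two terms gives rise to a series in our main result.

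\begin{theorem}\label{main}
Let $D$ be well spread, let $\psi:\N\to\R_+$ be non-increasing, and let $0<t<s$. Then, $H^t(W(\psi)\cap K)=0$ if both of the series
\begin{equation}\label{series}
\sum_{q=1}^\infty q^d\Big(\frac{\psi(q)}q\Big)^{t+d-s}\qquad\text{and}\qquad\sum_{q=1}^\infty q^{s-1}(\log q)\Big(\frac{\psi(q)}q\Big)^t
\end{equation}
converge, and $H^t(W(\psi)\cap K)=\infty$ otherwise.
\end{theorem}

\begin{corollary}\label{cor}
Let $D$ be well spread. Then, for every $v>1/d$,
$$\dim_H(W(v)\cap K)=\max\Big\{s-d+\frac{d+1}{v+1},\ \frac s{v+1}\Big\},$$
and the Hausdorff measure in this dimension is infinite. The two terms cross at $v=1/(d-s)$.
\end{corollary}
\begin{proof}
For $\psi(q)=q^{-v}$, the first series in \eqref{series} converges exactly when $(v+1)(t+d-s)>d+1$, and the second exactly when $(v+1)t>s$. The stated maximum lies in $(0,s)$, so Theorem \ref{main} applies at this value and on both sides of it.
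\end{proof}

Some hypothesis on $D$ is needed. The Sierpi\'nski carpet contains $[0,1]\times\{0\}$, so the formula in Corollary \ref{cor} fails for it when $v$ is large. Our hypothesis forces $d\ge128$, and we have not optimized its constants. We do not settle the original conjecture, where $d=1$: the method needs the codimension $d-s$ to be large.

Here is the idea. For a denominator $q$ with $n$ digits, reaching the phase transition requires control of the Fourier coefficients of the natural measure on $K$ at the points $qk$, where $k\in\Z^d$ has $\ell=n/(d-s)$ digits. The lowest $\ell$ and the highest $\ell$ digits of $qk$ are handled by Parseval's identity with only a constant loss. Each block of intermediate digits that determines $k$ gives a further saving. Denominators with few such blocks are rare. Those with none are very close to $b^n$ times a rational number of small height, and for them we save a power of the height.

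Counting rationals near missing digit sets through Fourier coefficients follows Yu \cite{Yu} and Chow, Varj\'u, and Yu \cite{CVY}. Splitting the Fourier transform into blocks of digits and using its moments is familiar from the study of integers with missing digits \cite{Konyagin,Maynard}. The logarithm coming from eventually periodic points appears, for intrinsic approximation on the middle-third Cantor set, in the work of Tan, Wang, and Wu \cite{TWW}. Our final Cantor construction is of the type used in the Mass Transference Principle of Beresnevich and Velani \cite{BV} and in \cite{Yu,Chen}.

\subsection*{Overview}
In \S\ref{S2}, we give examples of well spread digit sets, relate counting to Fourier coefficients, and study blocks of digits. In \S\ref{S3}, we prove the upper bound in Theorem \ref{count} and the convergence case of Theorem \ref{main}. The lower bound and the divergence case are proved in \S\ref{S4}.

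\section{Preliminaries}\label{S2}
\subsection{Notations.}
We write $A\lesssim B$ or $A=O(B)$ if $A\le CB$ for a constant $C$ depending only on $b$, $D$, and, when it is present, $t$. We write $A\asymp B$ if $A\lesssim B\lesssim A$. Balls $B(z,\rho)$ are open, and $\|\cdot\|$ is the distance to the nearest integer point. For $n\in\N$ we always put
$$c=d-s,\qquad T=b^n,\qquad\ell=\lfloor n/c\rfloor,\qquad\cB=\{k\in\Z^d:|k|<b^\ell\}.$$
Outside Proposition \ref{examples}, $D$ is well spread and $m$ is as in \eqref{spread}. Then $s,c\ge16m\ge32$, and
\begin{equation}\label{ell}
b^{c\ell}\asymp T,\qquad b^\ell\le T^{1/(16m)},\qquad 4m\ell\le\frac{sn}{4d}.
\end{equation}

\subsection{Missing digit sets and their branches.}
For a word $\omega=(u_1,\dots,u_j)\in D^j$ of length $|\omega|=j$, let $f_\omega(z)=u_1b^{-1}+\dots+u_jb^{-j}+b^{-j}z$ and $K_\omega=f_\omega(K)$. Let $\mu$ be the law of $\sum u_jb^{-j}$, where the $u_j$ are independent and uniform in $D$. The measures $\mu_\omega=(f_\omega)_*\mu$ are the \emph{branches} of $\mu$. The sets $K_\omega$ with $|\omega|=j$ lie in distinct closed $b$-adic cubes of side $b^{-j}$. Consequently, $\mu(B(z,\rho))\lesssim\rho^s$ for all balls, and $\mu(B(z,\rho))\gtrsim\rho^s$ if $z\in K$ and $\rho\lesssim1$. By independence of the digits,
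\begin{equation}\label{product}
|\widehat{\mu_\omega}(\xi)|=\prod_{j>|\omega|}g(\xi/b^j).
\end{equation}

\begin{proposition}\label{examples}
Fix a prime $b$.
\begin{enumerate}[(1)]
\item Let $0<\delta<1/2$ and $b^{\delta d}\le M\le b^{(1-\delta)d}$. A uniformly random $M$-element subset of $\{0,\dots,b-1\}^d$ is well spread with probability tending to $1$ as $d\to\infty$, uniformly in $M$.
\item If $D_0\subset\{0,\dots,b-1\}$ and $2\le\#D_0<b$, then $D_0^d$ is well spread for all large $d$. For $b=3$ and $D_0=\{0,2\}$, this holds for $d\ge1250$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $E(\theta)$ be the difference between the averages of $e^{2\pi iu\cdot\theta}$ over $D$ and over $\{0,\dots,b-1\}^d$. Hoeffding's inequality for sampling without replacement \cite{Hoeffding} gives $\mathbb{P}(|E(\theta)|\ge x)\le4e^{-Mx^2/4}$. Apply it with $x=M^{-1/3}$ at the $b^{d^2}$ points of $b^{-d}\Z^d/\Z^d$. Since $E$ is $4\pi bd$-Lipschitz, we get $\sup|E|\le2M^{-1/3}$ with probability tending to $1$. For the full digit set, Parseval's identity gives $\sum_yg(\theta+y/b)^2=1$. So for $m=\lceil6/\delta\rceil$, Minkowski's inequality bounds the sum in \eqref{spread} by
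$$(1+2b^{d/m}M^{-1/3})^m\le(1+2b^{-\delta d/6})^m,$$
which tends to $1$. Also, $s(d-s)/d\ge\delta d/2$ tends to infinity.

(2) Let $g_0$ be the function $g$ for $D_0$. As $b$ is prime, $g_0(\theta)$ and $g_0(\theta+y/b)$ cannot both equal $1$ when $b\nmid y$. By compactness, there is $\eta<1$ such that, for each $\theta$, at most one of the $b$ numbers $g_0(\theta+y/b)$ exceeds $\eta$. The sum in \eqref{spread} is thus at most $(1+b\eta^m)^d$. This tends to $1$ for $m=\lfloor s(d-s)/(16d)\rfloor$, which grows linearly in $d$.

For the middle-third Cantor set, $g_0(\theta)=|\cos2\pi\theta|$ and $\sum_yg_0(\theta+y/3)^4=9/8$. By convexity, $\sum_yg_0(\theta+y/3)^m\le1+8^{-m/4}$ for $m\ge4$. Since $s(d-s)>0.2328\,d^2$, we may take $m=\lfloor d/69\rfloor\ge18$. Then $d\,8^{-m/4}\le69(m+1)8^{-m/4}<0.12<(\log3)/8$, as required.
\end{proof}

\subsection{Fourier coefficients and rational points.}
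Let $\lambda$ be a probability measure on $\R^N/\Z^N$, where $N\in\{d,2d\}$, and let $R_1,\dots,R_N\in\N$. Integrating translates of a product of Fej\'er kernels shows that every box $U$ with side lengths $O(1/R_i)$ satisfies
\begin{equation}\label{fejer}
\lambda(U)\lesssim\frac1{R_1\cdots R_N}\sum_{|k_1|<R_1,\dots,|k_N|<R_N}|\widehat\lambda(k)|.
\end{equation}

\begin{lemma}\label{transfer}
There is a constant $C_0\ge b$ with the following property. Let $T/b\le q<T$, $R\in\N$, and $r=C_0/(RT)$.
\begin{enumerate}[(1)]
\item For every word $\omega$ with $|\omega|\le n$,
$$\#\{p\in\Z^d:\dist(p/q,K_\omega)\le r\}\lesssim b^{-s|\omega|}\,T^dr^c\sum_{|k|<R}|\widehat{\mu_\omega}(qk)|.$$
\item If $\sum_{0<|k|<R}|\widehat\mu(qk)|\le1/2$, then $\#\{p\in\Z^d:\dist(p/q,K)\le r\}\gtrsim T^dr^c$.
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with (2), which fixes $C_0$. Let $\lambda$ be the image of $\mu$ under $z\mapsto qz\bmod\Z^d$, and let $F$ be the product of $d$ Fej\'er kernels of order $R$. The hypothesis gives $\int F\,d\lambda\ge1/2$, and by \eqref{fejer} every cube of side $1/R$ has $\lambda$-measure $O(R^{-d})$. Since $F(y)\lesssim R^d\prod_i(1+R\|y_i\|)^{-2}$, the region $\|y\|>A/R$ contributes $O(1/A)$ to the integral. As $F\le R^d$, a large constant $A\ge1$ satisfies $\lambda\{\|y\|\le A/R\}\ge R^{-d}/4$. Put $C_0=bA$. The closed balls of radius $r$ about the points $p/q$ then have total $\mu$-measure $\gtrsim R^{-d}\asymp(Tr)^d$. Each has measure $O(r^s)$, which proves (2).

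For (1), each $p$ being counted satisfies $\mu_\omega(B(p/q,2r))\gtrsim(b^{|\omega|}r)^s$. These balls have bounded overlap, and $\|qz\|\le2C_0/R$ on them. Now apply \eqref{fejer} to the image of $\mu_\omega$ under $z\mapsto qz$.
\end{proof}

\subsection{Windows.}
A \emph{window} is a possibly empty interval of integers $I=(\alpha,\beta]$, where $0\le\alpha\le\beta$ are integers. Put $|I|=\beta-\alpha$ and
$$G_I(\xi)=\prod_{j\in I}g(\xi/b^j)\le1.$$
By \eqref{product}, $|\widehat\mu|$ is at most the product of the functions $G_I$ over any family of disjoint windows. The function $G_I$ is $b^\beta\Z^d$-periodic. The \emph{cells} of $I$ are the $b^{d|I|}$ sets $b^\alpha(y+[0,1)^d)+b^\beta\Z^d$, where $y\in\{0,\dots,b^{|I|}-1\}^d$. They partition $\R^d$.

\begin{lemma}\label{sampling}
For every window $I$, summing over its cells $U$, we have
$$\sum_U\sup_UG_I^2\lesssim b^{c|I|}\qquad\text{and}\qquad\sum_U\sup_UG_I^m\lesssim b^{|I|/8}.$$
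\end{lemma}
\begin{proof}
For $a\in\{2,m\}$, let $A_a=\sup_\theta\sum_yg(\theta+y/b)^a$, with $y$ as in \eqref{spread}. Then $A_2=b^c$ by Parseval's identity, and $A_m\le b^{1/8}$. For every $\eta\in\R^d$,
\begin{equation}\label{grid}
\sum_{y\in\{0,\dots,b^{|I|}-1\}^d}G_I\big(b^\alpha(y+\eta)\big)^a\le A_a^{|I|}.
\end{equation}
Indeed, the leading digit of $y$ affects only the factor $j=\beta$, so we can sum over it and continue by induction.

We finish by the usual Plancherel--P\'olya argument. The function $G_I(b^\alpha\eta)$ is the modulus of an exponential sum $P(\eta)$ with frequencies in $[0,1]^d$. Hence $P=P*\chi$ for a fixed Schwartz function $\chi$, and H\"older's inequality gives
$$\sup_{y+[0,1)^d}|P|^a\lesssim\int_{\R^d}|P(y+\eta)|^a(1+|\eta|)^{-d-1}\,d\eta.$$
Sum over $y$ and use \eqref{grid}.
\end{proof}

We will use this together with H\"older's inequality, in the following form. Let $\Xi$ be a finite family of points of $\R^d$ with weights $a(\xi)\in[0,1]$. Let $I_1,\dots,I_h$ be windows, $h\le2m$, such that every cell of every $I_i$ contains $O(1)$ members of $\Xi$. Then,
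\begin{equation}\label{holder}
\sum_{\xi\in\Xi}a(\xi)\prod_{i=1}^hG_{I_i}(\xi)^{1/2}\lesssim\Big(\sum_{\xi\in\Xi}a(\xi)\Big)^{1-\frac h{2m}}\,b^{(|I_1|+\dots+|I_h|)/(16m)}.
\end{equation}

We treat single denominators and pairs of denominators together. Let $J\in\{1,2\}$ and $\bq\in\{0,\dots,T-1\}^J$. For $\bk\in\cB^J$, write $\bq\cdot\bk=\sum_{i=1}^J q_ik_i\in\Z^d$. A window $(\alpha,\beta]$ \emph{separates} $\bq$ if
$$\big\|\bq\cdot\ba/b^\beta\big\|\ge b^{\alpha-\beta}\qquad\text{for all }\ba\in\Z^J\text{ with }0<|\ba|<2b^\ell.$$
In that case, for any fixed $\xi\in\R^d$, the points $\xi+\bq\cdot\bk$ with $\bk\in\cB^J$ lie in distinct cells of the window. An empty window never separates. Let $w(\bq,I)$ be the largest number of disjoint windows inside $I$ that separate $\bq$.

In the next two lemmas, $n$ is large, $I=(\alpha_0,n]$ with $\alpha_0\ge\ell$, and $\bq$ is uniformly distributed.

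\begin{lemma}\label{rare}
For $0\le h<2m$, we have $\mathbb{P}\big(w(\bq,I)\le h\big)\lesssim n^{O(1)}b^{J(h+1)\ell-|I|}$.
\end{lemma}
\begin{proof}
Whether $(\alpha,\beta]\subset I$ separates $\bq$ depends only on $\bq\bmod b^\beta$. Condition on $\bq\bmod b^\alpha$, fix $\ba\ne0$, and let $b^e$ be the largest power of $b$ dividing $\ba$. Then $\bq\cdot\ba/b^\beta$ is uniform on a coset of the subgroup of $\R/\Z$ generated by $b^{e+\alpha-\beta}$. So $\|\bq\cdot\ba/b^\beta\|<b^{\alpha-\beta}$ with probability at most $2b^{e+\alpha-\beta}$. There are $O(b^{J(\ell-e)})$ relevant vectors $\ba$ for each $e\le\ell$. Thus the conditional probability that $(\alpha,\beta]$ fails to separate is
\begin{equation}\label{fail}
O\big(nb^{J\ell-(\beta-\alpha)}\big).
\end{equation}

For as long as possible, let $\alpha_i\le n$ be the least integer such that $(\alpha_{i-1},\alpha_i]$ separates $\bq$. If $w(\bq,I)\le h$, this stops at some $\alpha_j$ with $j\le h$. The $j+1$ windows
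$$(\alpha_0,\alpha_1-1],\ \dots,\ (\alpha_{j-1},\alpha_j-1],\ (\alpha_j,n]$$
then fail to separate, and their total length is $|I|-j$. For each of the $n^{O(1)}$ possible sequences $(\alpha_i)$, apply \eqref{fail} to these windows in turn.
\end{proof}

\begin{lemma}\label{generic}
We have
$$T^{-J}\sum_{\bq:\,w(\bq,I)\ge2m}\ \sum_{\bk\in\cB^J\setminus\{0\}}G_I(\bq\cdot\bk)\lesssim\big(b^{J\ell-3|I|/4}\big)^{1/(2m)}.$$
\end{lemma}
\begin{proof}
Let $M(\bq)$ be the largest term of the inner sum. If $w(\bq,I)\ge2m$, then \eqref{holder} gives $\sum_\bk G_I(\bq\cdot\bk)^{1/2}\lesssim b^{|I|/(16m)}$. So the inner sum is $\lesssim(b^{|I|/8}M(\bq)^m)^{1/(2m)}$. By Jensen's inequality, it is enough to show that $\mathbb{E}M(\bq)^m\lesssim b^{J\ell-7|I|/8}$.

For $1\le i\le d$ and $y\in\R$, let $\Phi_i(y)=\sup\{G_I(\xi)^m:\xi_i=y\}$. Looking at a coordinate in which $\bk$ is nonzero, we find
$$M(\bq)^m\le\sum_{i=1}^d\ \sum_{\ba\in\Z^J,\ 0<|\ba|<b^\ell}\Phi_i(\bq\cdot\ba).$$
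Divide $[0,b^n)$ into $b^{|I|}$ half-open intervals of length $b^{\alpha_0}$. By Lemma \ref{sampling}, the suprema of $\Phi_i$ over these intervals have sum $O(b^{|I|/8})$. For each $\ba$, the residue $\bq\cdot\ba\bmod b^n$ is uniform on the multiples of some $b^e$ with $e<\ell\le\alpha_0$, so it is equally likely to lie in each interval. Hence $\mathbb{E}\Phi_i(\bq\cdot\ba)\lesssim b^{-7|I|/8}$, and we sum over $i$ and $\ba$.
\end{proof}

\section{An upper bound for the Hausdorff measure of $W(\psi)\cap K$}\label{S3}

This section rests on the following estimate. It is sharp, since the terms with $k=0$ already contribute $\asymp T$.

\begin{proposition}\label{key}
For all $n\in\N$,
$$\sum_{\substack{T/b\le q<T\\ b\nmid q}}\ \sum_{k\in\cB}|\widehat\mu(qk)|\lesssim T.$$
\end{proposition}
\begin{proof}
We may assume that $n$ is large. Let $I=(\ell,n]$, let $S(q)$ be the inner sum, and put
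$$E_q(k)=G_{(0,\ell]}(qk)\,G_{(n,n+\ell]}(qk),\qquad\text{so that}\qquad|\widehat\mu(qk)|\le E_q(k)G_I(qk).$$
As $b\nmid q$, each cell of $(0,\ell]$ contains $O(1)$ of the points $qk$. As $q\asymp b^n$, the same is true for $(n,n+\ell]$. Lemma \ref{sampling} and the Cauchy--Schwarz inequality give
\begin{equation}\label{ends}
\sum_{k\in\cB}E_q(k)\lesssim b^{c\ell}\le T.
\end{equation}

\medskip
\noindent\textbf{Part I. Denominators with a separating window.}
By Lemma \ref{generic}, the $q$ with $w(q,I)\ge2m$ contribute $O(T)$. Suppose $w(q,I)=h$ with $1\le h<2m$. By \eqref{holder} with the weights $E_q(k)$, and by \eqref{ends},
$$S(q)\lesssim T^{1-(8h-1)/(16m)}.$$
By Lemma \ref{rare} and \eqref{ell}, the number of such $q$ is $\lesssim n^{O(1)}b^{(h+2)\ell}\le n^{O(1)}T^{(h+2)/(16m)}$. Since $h+2<8h-1$, they contribute $O(T)$.

\medskip
\noindent\textbf{Part II. Denominators with no separating window.}
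If $w(q,I)=0$, then $I$ itself does not separate $q$. So there are integers $a,A,B$ with
$$qa=Ab^n+B,\qquad0<a<2b^\ell,\qquad|B|<b^\ell.$$
After division by a common factor, $\gcd(a,A)=1$. Also $0\le A\le a$, and $B\ne0$ because $b\nmid q$ and $a<b^n$. Let $\gamma\in[0,\ell+1]$ be the least integer with $\max\{a,|B|\}\le b^\gamma$. Given $\gamma$, $a$, and $A$, the integer $q$ lies in an interval of length $2b^\gamma/a$. So the number of $q$ with a given $\gamma$ is at most
$$\sum_{a\le b^\gamma}(a+1)(2b^\gamma/a+1)\lesssim b^{2\gamma}.$$
Since $(c-1/4)/m>2$, the proposition will follow by summing over $\gamma$ once we prove
\begin{equation}\label{major}
S(q)\lesssim T\,b^{-\gamma(c-1/4)/m}.
\end{equation}

Consider the disjoint windows $I_1=(\ell,\ell+\gamma+2]$ and $I_2=(n-\gamma-2,n]$ inside $I$. Partition $\cB$ into classes $F$ according to the cells of $I_1$ and $I_2$ that contain $qk$. Put
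$$M_F=\max_{k\in F}G_{I_1}(qk)G_{I_2}(qk),\qquad E_F=\sum_{k\in F}E_q(k).$$
Lemma \ref{sampling} gives $\sum_FM_F^m\lesssim b^{\gamma/4}$. We claim that
\begin{equation}\label{class}
E_F\lesssim b^{c(\ell-\gamma)}\qquad\text{for every class }F.
\end{equation}
Granting this, \eqref{major} follows from \eqref{ends} and H\"older's inequality:
$$S(q)\le\sum_FM_FE_F\le\Big(\sum_FE_F\Big)^{1-1/m}\Big(\max_FE_F\cdot\sum_FM_F^m\Big)^{1/m}.$$

To prove \eqref{class}, let $y$ be a coordinate of the difference of two elements of $F$. Then $|y|<2b^\ell$ and
\begin{equation}\label{two}
\|qy/b^n\|<b^{-\gamma-2},\qquad\|qy/b^{\ell+\gamma+2}\|<b^{-\gamma-2}.
\end{equation}
We have $qy/b^n=Ay/a+By/(ab^n)$, and $|By|<2b^{2\ell}\le b^n/2$. The first inequality in \eqref{two} therefore gives $\|Ay/a\|<1/a$, so $y=ay'$ for an integer $y'$. Now $qy\equiv By'\pmod{b^n}$ and $|By'|<2b^{\ell+\gamma}\le b^{\ell+\gamma+2}/2$. The second inequality in \eqref{two} then gives $|By'|<b^\ell$. Thus $|y'|\max\{a,|B|\}<2b^\ell$. For any $k_0\in F$, we conclude that
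$$F\subset\{k_0+ak':k'\in\Z^d,\ |k'|<2b^{\ell-\gamma+1}\}.$$

If $\gamma\ge\ell$, then $\#F\lesssim1$ and \eqref{class} is trivial. Otherwise, let $b^e$ be the largest power of $b$ dividing $B$, and let $e'=\lfloor\log_ba\rfloor$. Both $e$ and $e'$ are at most $\gamma$, so
$$I_3=(e,e+\ell-\gamma]\subset(0,\ell],\qquad I_4=(n+e',n+e'+\ell-\gamma]\subset(n,n+\ell].$$
Since $q(k_0+ak')\equiv qk_0+Bk'\pmod{b^n}$ and $B/b^e$ is prime to $b$, each cell of $I_3$ contains $O(1)$ of the points $qk$ with $k\in F$. Since $qa\asymp b^{n+e'}$, the same holds for $I_4$. As $E_q(k)\le G_{I_3}(qk)G_{I_4}(qk)$, Lemma \ref{sampling} and the Cauchy--Schwarz inequality prove \eqref{class}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{count}]
We show that
\begin{equation}\label{upper}
N(Q,r)\lesssim Q^{d+1}r^c+Q^s\log(2Q)\qquad\text{for }Q\ge1,\quad0\le r\le C_0/Q.
\end{equation}
Let $N_n^*(r)$ count the rational points within distance $r$ of $K$ whose denominator is prime to $b$ and lies in $[b^{n-1},b^n)$. For $r\le b^{-n}$, let $R$ be the largest integer with $R\le b^\ell$ and $C_0/(RT)\ge r$. Lemma \ref{transfer}(1), Proposition \ref{key}, and \eqref{ell} give
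$$N_n^*(r)\lesssim T^{d+1}(RT)^{-c}\lesssim b^{(d+1)n}r^c+b^{sn}.$$

If $r\ge1/(bQ)$, then \eqref{upper} is trivial, as each denominator contributes $O(Q^s)$ points. Otherwise, choose $n$ with $b^{n-1}\le Q<b^n$, so that $r\le b^{-n}$. Suppose $x$ is counted by $N(Q,r)$ and has denominator $b^aq$ with $b\nmid q$. It lies within $r$ of some $K_\omega$ with $|\omega|=a$. Then $f_\omega^{-1}(x)$ has denominator $q$ and lies within $b^ar$ of $K$. Hence
\[N(Q,r)\le\sum_{\substack{a\ge0,\ j\ge1\\ a+j\le n}}b^{sa}N_j^*(b^ar)\lesssim\sum_{a+j\le n}\big(b^{da+(d+1)j}r^c+b^{s(a+j)}\big)\lesssim b^{(d+1)n}r^c+nb^{sn}.\qedhere\]
\end{proof}

\begin{proof}[Proof of the convergence case of Theorem \ref{main}]
Put $r_n=\psi(b^n)/b^n$. By condensation, the two series in \eqref{series} converge or diverge together with, respectively,
\begin{equation}\label{condensed}
\sum_nb^{(d+1)n}r_n^{t+c}\qquad\text{and}\qquad\sum_nnb^{sn}r_n^t.
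\end{equation}
Suppose both converge. Then $r_n\le b^{-sn/t}\le b^{-n-1}$ for large $n$. For infinitely many $n$, a point of $W(\psi)\cap K$ lies within $r_n$ of a point counted by $N(b^{n+1},r_n)$. By \eqref{upper}, $\sum_nN(b^{n+1},r_n)r_n^t<\infty$. Therefore $H^t(W(\psi)\cap K)=0$.
\end{proof}

\section{A lower bound for the Hausdorff measure of $W(\psi)\cap K$}\label{S4}

We first produce a well distributed set of rational points for each of the two terms in Theorem \ref{count}. We then use these sets to build a measure on $W(\psi)\cap K$.

Let $I_0=(n-4m\ell,n]$. Let $\cQ$ be the set of integers $q\in[T/b,T)$ such that
$$w(q,I_0)\ge2m\qquad\text{and}\qquad\sum_{k\in\cB\setminus\{0\}}G_{I_0}(qk)\le\frac12.$$
By Lemmas \ref{rare} and \ref{generic} and Markov's inequality, only $o(T)$ integers in $[T/b,T)$ fail these conditions. So $\#\cQ\asymp T$ for large $n$.

\begin{proposition}\label{near}
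There is a constant $C_1\ge1$ such that the following holds for all large $n$. Let $R\in\N$ and $r=C_0/(RT)$, and suppose $T^{d+1}r^c\ge C_1nT^s$. Let $X$ be the set of points $p/q$ with $p\in\Z^d$, $q\in\cQ$, and $\dist(p/q,K)\le r$.
\begin{enumerate}[(1)]
\item We have $\#X\asymp T^{d+1}r^c$.
\item If $\rho\ge\rho_0:=T^{-1+s/(4d)}$, then $\#(X\cap B(z,\rho))\lesssim\#X\cdot\rho^s$ for every $z$.
\item If $R\ge nT^{1/d}$, then at least half of the points of $X$ are at distance $\gtrsim T^{-1-1/d}$ from all other points of $X$.
\end{enumerate}
\end{proposition}
\begin{proof}
The hypothesis gives $R\lesssim(T/n)^{1/c}$, so $R\le b^\ell$ for large $n$.

\medskip
\noindent\textbf{Part I. Size and distribution at large scales.}
By Lemma \ref{transfer} and the definition of $\cQ$, there are $\asymp T^{d+1}r^c$ pairs $(p,q)$ as in the statement. By \eqref{upper}, the number of these pairs whose $d+1$ entries have greatest common divisor exceeding $H\ge1$ is at most
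$$\sum_{H<h\le T}N(T/h,r)\lesssim H^{-d}T^{d+1}r^c+nT^s.$$
If $H$ and $C_1$ are large constants, this is less than half of all the pairs. Each point of $X$ is represented by at most $H$ of the remaining pairs. This proves (1).

In (2), we may assume $\rho\le1$. Let $j$ be the largest integer with $b^{-j}\ge\rho$. By \eqref{ell}, $j\le n-4m\ell$, so $|\widehat{\mu_\omega}|\le G_{I_0}$ whenever $|\omega|=j$. The points of $X\cap B(z,\rho)$ lie within $r$ of a union of $O(1)$ sets $K_\omega$ with $|\omega|=j$. Lemma \ref{transfer}(1) bounds their number by $O(\rho^sT^{d+1}r^c)$.

\medskip
\noindent\textbf{Part II. Separation.}
Let $R'=\lceil(C_2T)^{1/d}\rceil$, where $C_2$ is a large constant to be chosen. For large $n$, $R'\le R$. Call $x\in X$ \emph{crowded} if another point of $X$ is at distance less than $1/(2R'T)$ from it. Call $(q,q')\in\cQ^2$ \emph{independent} if $qa+q'a'\ne0$ for all integers $a,a'$ with $0<|a'|<2R'$.

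Suppose $x=p/q$ is crowded, with neighbor $p'/q'$, where $q,q'\in\cQ$. Then $0<\|q'x\|<1/(2R')$. The pair $(q,q')$ is independent, since a relation $qa+q'a'=0$ would put $q'x$ in $\Z^d/a'$. The ball $B(x,2r)$ has $\mu$-measure $\gtrsim r^s$, and on it $\|qz\|\lesssim1/R$ and $\|q'z\|\lesssim1/R'$. For fixed $q$ these balls have bounded overlap. Applying \eqref{fejer} to the image of $\mu$ under $z\mapsto(qz,q'z)$, we see that the number of crowded points is
\begin{equation}\label{crowded}
\lesssim r^{-s}(RR')^{-d}\sum_{(q,q')\text{ independent}}S(q,q'),\qquad S(q,q')=\sum_{k\in\cB}\sum_{|k'|<R'}|\widehat\mu(qk+q'k')|,
\end{equation}
with a constant independent of $C_2$. We claim that, for fixed $C_2$, the sum over $(q,q')$ is at most $(1+o(1))T^2$ as $n\to\infty$. Then \eqref{crowded} is $O(T^{d+1}r^c/C_2)$, and (3) follows from (1) when $C_2$ is large. In the proof of the claim, constants may depend on $C_2$.

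Let $I=(\ell,n]$ and $h=w((q,q'),I)$. By Lemma \ref{generic}, the pairs with $h\ge2m$ contribute at most $T^2+o(T^2)$, where $T^2$ accounts for $k=k'=0$.

Now fix an independent pair with $h<2m$, and put $h^*=\max\{h,1\}$. For each $k'$, let $\xi(k')$ be a point $qk+q'k'$ with $k\in\cB$ at which $|\widehat\mu|$ is largest. Since $w(q,I_0)\ge2m$, we can apply \eqref{holder} to the sum over $k$ of $|\widehat\mu(qk+q'k')|^{1/2}$. This gives
$$S(q,q')\lesssim b^{|I_0|/(16m)}\sum_{|k'|<R'}|\widehat\mu(\xi(k'))|^{1/2}.$$
If $h\ge1$, the points $\xi(k')$ lie in distinct cells of each of $h$ disjoint windows inside $I$. If $h=0$, we use the window $(0,n+\ell]$ instead. By independence, the $\xi(k')$ are distinct integer vectors of norm less than $2b^{n+\ell}$, so each cell of this window contains $O(1)$ of them. There are $O(T)$ vectors $k'$, and $|I_0|+n+\ell\le2n$. In both cases, a second application of \eqref{holder} gives
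$$S(q,q')\lesssim T^{1-(8h^*-2)/(16m)}.$$
By Lemma \ref{rare} and \eqref{ell}, there are $\lesssim n^{O(1)}T^{1+(2h+3)/(16m)}$ pairs with a given $h$. Since $2h+3<8h^*-2$ for every $h\ge0$, they contribute $o(T^2)$. This proves the claim.
\end{proof}

\begin{lemma}\label{periodic}
For large $n$, there is a set $Y\subset K$ of rational points with denominators less than $T$ such that $\#Y\asymp nT^s$ and, for every $z$,
$$\#(Y\cap B(z,\rho))\lesssim\begin{cases}n(\rho T)^s&\text{ if }\rho\ge1/T,\\ 1&\text{ if }\rho\le1/(nT).\end{cases}$$
\end{lemma}
\begin{proof}
Let $j$ be the least integer with $b^j\ge2n$. For $\omega=(u_1,\dots,u_n)\in D^n$ and $0\le a\le n-j$, let $x(\omega,a)\in K_\omega$ be the point whose digits are $\omega$ followed by infinitely many copies of $(u_{a+1},\dots,u_n)$. Its denominator divides $b^a(b^{n-a}-1)<T$.

Keep the pair $(\omega,a)$ if the word $(u_{a+1},\dots,u_{a+j})$ occurs at only one position in $\omega$. For random $\omega$, the subwords of length $j$ at two given distinct positions agree with probability $(\#D)^{-j}\le1/(2n)$, whether or not they overlap. So at least half of the $(n-j+1)T^s$ pairs are kept. The digit sequences of distinct kept pairs differ within their first $n+j$ terms.

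Let $Y$ consist of the points $x(\omega,a)$ of the kept pairs. A ball of radius $1/(nT)\asymp b^{-n-j}$ contains the points of $O(1)$ kept pairs. This gives the second bound and $\#Y\asymp nT^s$. A ball of radius $\rho\ge1/T$ meets $O((\rho T)^s)$ sets $K_\omega$ with $|\omega|=n$, and each $\omega$ gives at most $n$ points.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{count}]
By monotonicity we may assume $T=b^n$. Lemma \ref{periodic} gives $N(T,r)\gtrsim nT^s$. If $T^{d+1}r^c$ exceeds a sufficiently large multiple of $nT^s$, then Proposition \ref{near}(1) with $R=\lceil C_0/(Tr)\rceil$ gives $N(T,r)\gtrsim T^{d+1}r^c$.
\end{proof}

The next proposition combines many scales into one measure. No independence between the scales is needed.

\begin{proposition}\label{measure}
Let $0<t<s$. Let $(r_n)$ be a positive sequence with $r_{n+1}\le r_n/b$ for which at least one of the series \eqref{condensed} diverges. For every $\varepsilon>0$ and $n_0\in\N$, there is a finite convex combination $\nu$ of branches of $\mu$ with the following properties.
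\begin{enumerate}[(1)]
\item For each branch $\mu_\tau$ occurring in $\nu$, there are $n\ge n_0$ and a rational point $x$ with denominator less than $b^n$ such that $K_\tau\subset B(x,r_n)$.
\item For all balls, $\nu(B(z,\rho))\le C\rho^s+\varepsilon\rho^t$, where $C$ depends only on $b$, $D$, and $t$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{Part I. Choice of the rational points.}
After decreasing the $r_n$, while keeping $r_{n+1}\le r_n/b$, we will find a set $\mathcal N\subset\N$ and finite sets $X_n$, $n\in\mathcal N$, as follows. The points of $X_n$ have denominators less than $b^n$ and lie within $r_n/2$ of $K$. The numbers $a_n=\#X_n\cdot r_n^t$ satisfy $a_n\lesssim1$ and $\sum_{n\in\mathcal N}a_n=\infty$. Finally, for some $\kappa>0$ depending only on $d,s,t$, and for all balls,
\begin{equation}\label{local}
\#(X_n\cap B(z,\rho))\lesssim\#X_n\cdot\rho^s+b^{-\kappa n}(\rho/r_n)^t+1.
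\end{equation}

\smallskip
\noindent\emph{Case 1: the second series diverges.} Replace $r_n$ by $\min\{r_n,(nT^s)^{-1/t}\}$. This replaces each term of the series by its minimum with $1$, so the series still diverges. For all large $n$, let $X_n$ be the set $Y$ of Lemma \ref{periodic}. The lemma gives \eqref{local} unless $1/(nT)<\rho<1/T$. In that range the left side is $O(n)$, while $(\rho/r_n)^t\ge n^{1-t}T^{s-t}$. So \eqref{local} holds with $\kappa=(s-t)/2$.

\smallskip
\noindent\emph{Case 2: only the first series diverges.} Replace $r_n$ by $\min\{r_n,T^{-(d+1)/(t+c)}\}$. The first series still diverges, with terms at most $1$, and the second still converges. Put $R=\lceil2C_0/(Tr_n)\rceil$ and $r=C_0/(RT)$, so that $r\asymp r_n$ and $r\le r_n/2$. As $t+c<d$, we have $R\ge nT^{1/d}$ for large $n$.

Let $\mathcal N$ consist of the large $n$ with $T^{d+1}r^c\ge C_1nT^s$. The terms of the first series for which this inequality fails are dominated by those of the second series. So the first series diverges along $\mathcal N$. For $n\in\mathcal N$, let $X_n$ be the set of separated points given by Proposition \ref{near}(3). Then $a_n\asymp T^{d+1}r_n^{t+c}$.

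Put $\rho_1=T^{-1-1/d}\ge r_n$. For $\rho\ge\rho_0$ and for $\rho\le\rho_1$, \eqref{local} follows from parts (2) and (3) of Proposition \ref{near}. Let $\rho_1<\rho<\rho_0$. The left side of \eqref{local} is $O(r_n^{-t}\rho_0^s)$, by part (2) and $a_n\lesssim1$. It is also $O((\rho/\rho_1)^s)$, because the points of $X_n$ are at mutual distances $\gtrsim\rho_1$ and lie within $\rho_1$ of $K$. The geometric mean of these bounds, with weights $1-t/s$ and $t/s$, is
$$(\rho/r_n)^t\cdot\rho_0^{s-t}\cdot r_n^{t^2/s}\rho_1^{-t}.$$
Using $r_n\le T^{-(d+1)/(t+c)}$ and $t/(t+c)\le s/d$, we obtain
$$\log_T\big(r_n^{t^2/s}\rho_1^{-t}\big)\le\frac{(d+1)\,t\,c\,(s-t)}{d\,s\,(t+c)}\le(s-t)\frac{(d+1)c}{d^2}\le(s-t)\Big(1-\frac{s-1}d\Big).$$
Since $\rho_0=T^{-1+s/(4d)}$, \eqref{local} holds with $\kappa=(s-t)(3s-4)/(4d)>0$.

\medskip
\noindent\textbf{Part II. Construction of $\nu$.}
For $n\in\mathcal N$ and $x\in X_n$, choose a word $\tau=\tau(x,n)$ with $K_\tau\subset B(x,r_n)$ and $b^{-|\tau|}\asymp r_n$. The measure $\lambda_n=r_n^t\sum_{x\in X_n}\mu_{\tau(x,n)}$ has total mass $a_n$. If $\rho\ge r_n$, then \eqref{local} gives
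$$\lambda_n(B(z,\rho))\le r_n^t\,\#(X_n\cap B(z,2\rho))\lesssim a_n\rho^s+b^{-\kappa n}\rho^t+r_n^t.$$
If $\rho<r_n$, then \eqref{local} and $a_n\lesssim1$ show that $O(1)$ of the sets $K_{\tau(x,n)}$ meet $B(z,\rho)$. So $\lambda_n(B(z,\rho))\lesssim r_n^t(\rho/r_n)^s$. In all cases,
$$\lambda_n(B(z,\rho))\lesssim a_n\rho^s+\rho^t\Big(b^{-\kappa n}+\min\big\{(r_n/\rho)^t,(\rho/r_n)^{s-t}\big\}\Big).$$
Since $r_{n+1}\le r_n/b$, the sum over $n$ of the last bracket is bounded uniformly in $\rho$. Let $\mathcal N'$ be a nonempty finite subset of $\mathcal N\cap[n_0,\infty)$, and put $A=\sum_{n\in\mathcal N'}a_n$ and $\nu=A^{-1}\sum_{n\in\mathcal N'}\lambda_n$. Then $\nu(B(z,\rho))\lesssim\rho^s+\rho^t/A$, and $A$ can be made as large as we wish.
\end{proof}

\begin{proof}[Proof of the divergence case of Theorem \ref{main}]
Let $r_n=\psi(b^n)/b^n$. This sequence satisfies the hypotheses of Proposition \ref{measure}, and so does each of its shifts $(r_{n+L})_n$. We construct integers $0=L_0<L_1<\cdots$ and probability measures
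$$\nu_j=\sum_{|\omega|=L_j}\pi_\omega\mu_\omega,$$
starting with $\nu_0=\mu$. Given $\nu_j$, apply Proposition \ref{measure} to $(r_{n+L_j})_n$ with $\varepsilon=b^{-tL_j}/(j+1)$ and $n_0=j+1$, and call the resulting measure $\nu$. For $|\omega|=L_j$, the measure $(f_\omega)_*\nu$ is supported on $K_\omega$ and satisfies
\begin{equation}\label{scaled}
(f_\omega)_*\nu(B(z,\rho))\le Cb^{sL_j}\rho^s+\frac{\rho^t}{j+1}.
\end{equation}
Set $\nu_{j+1}=\sum_{|\omega|=L_j}\pi_\omega(f_\omega)_*\nu$. This is a finite convex combination of branches $\mu_{\omega\tau}$. Each branch is the average of its $b^s$ immediate sub-branches, so we can rewrite $\nu_{j+1}$ using words of a common length $L_{j+1}>L_j$. Since $t<s$, taking $L_{j+1}$ large ensures that
\begin{equation}\label{weights}
\pi_\omega\le\frac{b^{-tL_{j+1}}}{j+1}\qquad\text{for }|\omega|=L_{j+1}.
\end{equation}
The weights $\pi_\omega$ are consistent from one stage to the next. They define a probability measure on $D^\N$, whose image in $K$ we denote by $\nu_\infty$.

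We check that $\nu_\infty(W(\psi))=1$. If $\mu_{\omega\tau}$ occurs in $\nu_{j+1}$, then $K_{\omega\tau}\subset B(x,r_n)$ for some $n>j$ and some rational point $x$ with denominator less than $b^n$. This follows from Proposition \ref{measure}(1), since $f_\omega$ does not increase distances and multiplies denominators by at most $b^{L_j}$. After multiplying numerator and denominator by a power of $b$, we can write $x=p/q$ with $b^{n-1}\le q<b^n$. Then $r_n\le\psi(q)/q$. So, for every $j$, $\nu_\infty$-almost every $z$ satisfies $|qz-p|<\psi(q)$ for some $p$ and some $q\ge b^j$.

Finally, let $j\ge1$ and $b^{-L_{j+1}}\le\rho\le b^{-L_j}$. Any $K_\omega$ with $|\omega|=L_{j+1}$ that meets $B(z,\rho)$ is contained in $B(z,2\rho)$. The latter ball meets $O(1)$ sets $K_\omega$ with $|\omega|=L_j$. By \eqref{scaled}, and by \eqref{weights} at the previous stage,
$$\nu_\infty(B(z,\rho))\le\nu_{j+1}(B(z,2\rho))\lesssim\frac{b^{(s-t)L_j}\rho^s+\rho^t}j\lesssim\frac{\rho^t}j.$$
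Hence $\nu_\infty(B(z,\rho))\lesssim\rho^t/j$ for all $\rho\le b^{-L_j}$. Summing this bound over an arbitrary fine cover, as in the Mass Distribution Principle \cite{Fal}, gives $H^t(W(\psi)\cap K)\gtrsim j$. As $j$ is arbitrary, $H^t(W(\psi)\cap K)=\infty$.
\end{proof}

\end{document}
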